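\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\title{A lower bound theorem for polytopes with any number of vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a lower bound for the number of $m$-dimensional faces of a $d$-polytope with $v$ vertices, with no restriction on $v$. In each dimension $d\ge4$ we obtain the exact minimum, for all $m$ at once, for a set of values of $v$ of density one. For the other values the error is at most $\binom d{m+1}$. Sharp bounds for general $d$ and $m$ were previously available only for $v\le 3d-1$. As a consequence we prove Kalai's generalised upper bound conjecture: a $d$-polytope with at least as many facets as a cyclic $d$-polytope has at least as many faces of every dimension.
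\end{abstract}
\maketitle

\section{Introduction}

How few $m$-dimensional faces can a $d$-polytope with $v$ vertices have? Write $f_m(P)$ for the number of $m$-faces of $P$, and $F_m(v,d)$ for the set of values of $f_m(P)$ over all $d$-polytopes with $v$ vertices. Gr\"unbaum \cite[\S10.2]{G} conjectured that, for $d<v\le2d$, the least member of this set is
$$\phi_m(v,d)=\binom{d+1}{m+1}+\binom d{m+1}-\binom{2d+1-v}{m+1}.$$
Pineda-Villavicencio, Ugon and Yost \cite{PUY} proved this for $m=1$ and for $m\ge0.62d$, and Xue \cite{X1} proved it for all $m$. Our aim is to remove the restriction on $v$.

Fix $d\ge3$ and put $\delta=\lfloor d/2\rfloor$. For monomials in $z_1,z_2,\ldots$, say that $\mu$ \emph{precedes} $\nu$ if $\mu$ has the smaller exponent at the last variable where their exponents differ. The monomials of degree at most $\delta$ then form a list
$$1,\ z_1,\ \ldots,\ z_1^\delta,\ z_2,\ z_1z_2,\ \ldots,\ z_2^\delta,\ z_3,\ \ldots$$
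Let $\cO_N$ consist of its first $N$ members, and define
$$\Phi_m(N)=\sum_{\nu\in\cO_N}\left[\binom{d+1-\deg\nu}{m+1}-\binom{\deg\nu}{m+1}\right],\qquad v_N=\Phi_0(N)=\sum_{\nu\in\cO_N}(d+1-2\deg\nu).$$
Thus $v_1=d+1$, $v_2=2d$, and $\Phi_m(2)=\phi_m(2d,d)$. Consecutive numbers $v_N$ differ by at most $d-1$.

Our main result, in \S4, is that every $d$-polytope $P$ with at least $v_N$ vertices satisfies
$$f_m(P)\ge\Phi_m(N)\qquad\text{for all }m.$$
A single simple polytope with $v_N$ vertices gives equality for every $m$. For instance, a $6$-polytope with $25$ vertices has at least $101$ two-dimensional faces, and $101$ occurs.

In \S5, we deduce the exact value of $\min F_m(v,d)$ for almost all $v$, in every dimension $d\ge4$. For the remaining $v$ we determine it to within $\binom d{m+1}$.

Earlier sharp bounds concern polytopes with few vertices. The case $v=2d+1$ was begun in \cite{PUY} and continued in \cite{PY,X2}. The furthest result known to us is that of Pineda-Villavicencio and Wang \cite{PW}, which reaches $v=3d-1$. For arbitrary $v$, Hinman \cite{H1} proved that
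$$f_m(P)\ge\rho_mf_0(P),\qquad\text{where}\quad\rho_m=\frac12\left[\binom{\lceil d/2\rceil}m+\binom{\lfloor d/2\rfloor}m\right],$$
and later improved this by an additive constant \cite{H2}. Our theorem contains the displayed inequality.

More is known for simplicial polytopes, and dually for simple ones. Let $C(n,d)$ denote the cyclic $d$-polytope with $n$ vertices.

\begin{theorem}[Kalai \cite{K}]\label{kalai}
If $Q$ is a simplicial $d$-polytope with $f_{d-1}(Q)\ge f_{d-1}(C(n,d))$, then $f_m(Q)\ge f_m(C(n,d))$ for every $m$.
\end{theorem}

Kalai conjectured in 1991 that the word ``simplicial'' can be deleted. This is the \emph{generalised upper bound conjecture}; see \cite{H2} for a recent discussion. We prove it in \S4 as a special case of the main result.

Kalai's proof uses the $g$-theorem and algebraic shifting. Ours rests on a substitute for the $h$-vector, which we construct in \S3 for every polytope, from the restrictions of its Wachspress coordinates to generic subspaces. An elementary property of height functions, proved in \S2, takes the place of the Dehn--Sommerville equations. For standard facts about polytopes we refer to \cite{G,Z}.

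\section{Faces above and below a vertex}

A polytope counts as a face of itself, and the empty face has dimension $-1$. A \emph{height function} on a $d$-polytope $P$ is a linear function which takes distinct values at the vertices. Given one, let $d^-(u)$ be the largest dimension of a face whose highest vertex is $u$, and $d^+(u)$ the largest dimension of a face whose lowest vertex is $u$.

If $P$ is simple, then $d^-(u)+d^+(u)=d$. This underlies the dual form of McMullen's proof of the Upper Bound Theorem \cite{M1}. In general an inequality survives. It is analogous to a dimension inequality for flips in birational geometry \cite[\S5-1]{KMM}, but has a short direct proof.

\begin{lemma}\label{updown}
For every height function and every vertex $u$, we have $d^-(u)+d^+(u)\ge d$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Let $Q$ be the vertex figure at $u$, that is, the section of $P$ by a hyperplane separating $u$ from the other vertices. The $i$-faces of $Q$ correspond to the $(i+1)$-faces of $P$ containing $u$. Call a vertex of $Q$ \emph{high} or \emph{low} according as it is above or below $u$. Then $u$ is the lowest (highest) vertex of a face precisely when all vertices of the corresponding face of $Q$ are high (low).

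If no vertex of $Q$ is high, then $d^-(u)=d$. Otherwise, perturb the given function to a height function on $Q$, keeping all low vertices below all high ones, and let $q$ be the lowest high vertex. By induction, $q$ is the lowest vertex of a face $A$ of $Q$ and the highest vertex of a face $B$ of $Q$, with $\dim A+\dim B\ge d-1$. All vertices of $A$ are high, so $d^+(u)\ge\dim A+1$. Choose a facet of $B$ which avoids $q$ (the empty face if $B=\{q\}$). All its vertices are low, so $d^-(u)\ge\dim B$.
\end{proof}

At a nonsimple vertex we can do better by choosing the height function.

\begin{lemma}\label{nonsimple}
If $P$ is not simple and $1\le j\le d-2$, then some height function and some vertex $u$ satisfy $d^-(u)\ge d-j$ and $d^+(u)\ge j+1$.
\end{lemma}

\begin{proof}
We claim that a $D$-polytope $Q$, other than a simplex, has disjoint faces of dimensions $j$ and $D-j$ whenever $1\le j\le D-1$. This is clear for $D=2$. Let $D\ge3$, and assume by symmetry that $j\le D-2$. As $Q$ is not a simplex, it is not both simple and simplicial.

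Suppose that some facet $F$ is not a simplex. By induction, $F$ has disjoint faces $A$ and $B$ of dimensions $j$ and $D-1-j$. Some $(D-j)$-face of $Q$ contains $B$ and does not lie in $F$. It meets $F$ exactly in $B$, so it is disjoint from $A$.

Suppose instead that the vertex figure at some vertex $q$ is not a simplex. By induction, $Q$ has faces $A$ and $B$ of dimensions $j+1$ and $D-j$ which meet only in $q$. A facet of $A$ avoiding $q$ is disjoint from $B$. This proves the claim.

Now let $u$ be a nonsimple vertex of $P$. Its vertex figure has disjoint faces of dimensions $j$ and $d-1-j$, and some hyperplane through $u$ separates them strictly. A small perturbation of a linear function defining this hyperplane, with the appropriate sign, is the required height function.
\end{proof}

\section{An $h$-vector for general polytopes}

Recall that $(h_0,\ldots,h_d)$ is an \emph{$M$-sequence} if some nonempty set of monomials, closed under division, has exactly $h_j$ members of degree $j$ for $0\le j\le d$. The partial sums of an $M$-sequence form another one, as we see by adjoining a new variable.

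Place the $d$-polytope $P$ in an affine hyperplane of $\R^{d+1}$ which misses the origin. For each facet $F$, choose a linear form $\ell_F$ which vanishes on $F$ and is positive on the rest of $P$. For a nonempty face $G$, write $\langle G\rangle$ for its linear span and $G^\perp$ for the space of linear forms vanishing on it. The \emph{codimension} of $G$ is $d-\dim G=\dim G^\perp$.

The forms $\ell_F$ with $F\supseteq G$ generate a pointed cone $C_G$ which spans $G^\perp$. The facets of $C_G$ are the cones $C_{G'}$, where $G'$ \emph{covers} $G$, meaning that $G'\supset G$ and $\dim G'=\dim G+1$. For $x$ interior to the cone over $P$, put
$$\Omega_G(x)=\int_{C_G}e^{-\eta(x)}\,d\eta ,$$
using Euclidean measure on $G^\perp$; in particular $\Omega_P=1$. Triangulating $C_G$ without new rays gives
\begin{equation}\label{rational}
\Omega_G=\sum_\sigma \frac{c_\sigma}{\prod_{F\in\sigma}\ell_F},\qquad c_\sigma>0 .
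\end{equation}
Here $\sigma$ runs over the maximal cones of the triangulation, each regarded as a set of facets $F\supseteq G$ whose forms $\ell_F$ are a basis of $G^\perp$. So $\Omega_G$ is a rational function on $\R^{d+1}$.

These functions are well known. They give the canonical forms \cite{ABL} of the tangent cones of $P$. For vertices $u$, the $\Omega_u$ are, after normalisation, the Wachspress coordinates of $P$ in the generality introduced by Warren \cite{W}. We need one standard identity.

\begin{lemma}\label{stokes}
If $G\ne P$ and $\eta_0\in G^\perp$, then $\eta_0\Omega_G$ is a linear combination, with constant coefficients, of the $\Omega_{G'}$ with $G'$ covering $G$.
\end{lemma}

\begin{proof}
Fix $x$ interior to the cone over $P$. The vector field $\eta\mapsto-e^{-\eta(x)}\eta_0$ on $G^\perp$ has divergence $\eta_0(x)e^{-\eta(x)}$, and it decays exponentially on $C_G$. The divergence theorem gives $\eta_0(x)\Omega_G(x)=\sum_{G'}(\eta_0\cdot n_{G'})\Omega_{G'}(x)$, where $n_{G'}$ is the inner unit normal to the facet $C_{G'}$.
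\end{proof}

Now choose a generic basis $e_0,\ldots,e_d$ of $\R^{d+1}$, with coordinates $y_0,\ldots,y_d$, and let $\Lambda_j$ be the span of $e_0,\ldots,e_j$. \emph{Generic} means that the basis avoids finitely many proper algebraic sets. We require each $\Lambda_j$ to be in general position with respect to all the subspaces $\langle G\rangle$ and their intersections. Further conditions appear in the proofs of Lemmas~\ref{macaulay} and~\ref{triangular}.

No $\ell_F$ vanishes identically on $\Lambda_j$, so the functions $\Omega_G$ can be restricted to it. Let $W$ be the real vector space spanned by the $\Omega_u$, as $u$ runs over the vertices. Define
$$w_j=\dim W|_{\Lambda_j},\qquad h_j=w_j-w_{j-1}\qquad(0\le j\le d),$$
where $w_{-1}=0$. The next three lemmas give the properties of these numbers.

\begin{lemma}\label{macaulay}
$(h_0,\ldots,h_d)$ is an $M$-sequence.
\end{lemma}

\begin{proof}
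By \eqref{rational}, multiplication by $\prod_F\ell_F$ turns $W$ into a nonzero space of homogeneous polynomials of degree $r=f_{d-1}(P)-d\ge1$. It does not change the numbers $w_j$. Let $\mathcal B$ be the set of leading monomials of the members of this space, in the reverse lexicographic order with $y_0>\cdots>y_d$. A nonzero homogeneous polynomial vanishes on $\Lambda_j$ exactly when its leading monomial involves one of $y_{j+1},\ldots,y_d$. Hence $h_j$ counts the members of $\mathcal B$ whose last variable is $y_j$.

Galligo's theorem on generic initial ideals in characteristic zero \cite[\S15.9]{E} says that, in generic coordinates, $\mathcal B$ is strongly stable: replacing a factor $y_b$ of a member by $y_a$, with $a<b$, gives another member.

We now use a known correspondence (compare \cite{Mu}). Send
$$y_{i_1}\cdots y_{i_r}\longmapsto z_1^{i_1}z_2^{i_2-i_1}\cdots z_r^{i_r-i_{r-1}}\qquad(i_1\le\cdots\le i_r).$$
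This map is injective, and the image has degree $i_r$. Dividing the image by a variable $z_k$ which occurs in it corresponds to lowering each of $i_k,\ldots,i_r$ by one. So the image of $\mathcal B$ is closed under division, and it has $h_j$ members of degree $j$.
\end{proof}

\begin{lemma}\label{count}
For $0\le m\le d$, we have $f_m(P)\ge\sum_{j=0}^d h_j\binom{d-j}m$.
\end{lemma}

\begin{proof}
Let $W_a$ be the span of the products of members of $W$ with homogeneous polynomials of degree $a$, and put $D(a,i)=\dim W_a|_{\Lambda_i}$.

If $\dim G<m$, then $\langle G\rangle\cap\Lambda_{d-m}=0$. Hence every linear form agrees on $\Lambda_{d-m}$ with a member of $G^\perp$. Applying Lemma~\ref{stokes} $m$ times, we find that $W_m|_{\Lambda_{d-m}}$ lies in the span of the restrictions of the $\Omega_G$ with $\dim G=m$. Therefore
$$f_m(P)\ge D(m,d-m).$$

For $a,i\ge1$, restriction maps $W_a|_{\Lambda_i}$ onto $W_a|_{\Lambda_{i-1}}$, and its kernel contains $y_iW_{a-1}|_{\Lambda_i}$. So
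$$D(a,i)\ge D(a,i-1)+D(a-1,i).$$
Also $D(0,i)=w_i$ and $D(a,0)=h_0$. Induction and Pascal's identity now give
$$D(a,i)\ge\sum_{j\le i}h_j\binom{a+i-j}a .$$
Take $a=m$ and $i=d-m$.
\end{proof}

The link with \S2 is a triangularity argument, in the spirit of Alon and Kalai's proof of the Upper Bound Theorem \cite{AK}.

\begin{lemma}\label{triangular}
For every height function and $0\le j\le d$, the number of vertices $u$ with $d^-(u)\ge d-j$ is at most $w_j$.
\end{lemma}

\begin{proof}
Let $G$ be a face of codimension $j$, and let the vector $x_G$ span the line $\Lambda_j\cap\langle G\rangle$. By general position, $\ell_F(x_G)=0$ only if $F\supseteq G$. For a vertex $u$, consider
$$\Theta(G,u)=\lim_{s\to0}s^j\,\Omega_u(x_G+se_0).$$
We claim that this limit exists, and is nonzero exactly when $u\in G$.

Each set $\sigma$ in the expression \eqref{rational} for $\Omega_u$ gives independent forms vanishing at $u$. So at most $j$ members of $\sigma$ contain $G$, and at most $j-1$ do if $u\notin G$. Thus $\Theta(G,u)=0$ when $u\notin G$. When $u\in G$,
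$$\Theta(G,u)=\sum_\sigma c_\sigma\prod_{F\in\sigma,\ F\supseteq G}\ell_F(e_0)^{-1}\prod_{F\in\sigma,\ F\not\supseteq G}\ell_F(x_G)^{-1},$$
summed over those $\sigma$ which have exactly $j$ members containing $G$. There is at least one such $\sigma$, because $C_G$ is a $j$-dimensional face of $C_u$.

This expression is homogeneous in $x_G$, and by Cramer's rule we may take $x_G$ to depend polynomially on the basis. It is then a rational function of the basis. It is not identically zero. Indeed, we can choose a basis with $e_0$ in the relative interior of $P$, with $e_j$ in the relative interior of $G$, and with $\Lambda_j\cap\langle G\rangle=\R e_j$; then all the terms have the same sign. So for a generic basis the claim holds for all $G$ and $u$.

Let $U$ be the set of vertices with $d^-(u)\ge d-j$. Suppose that $\sum_{u\in U}\lambda_u\Omega_u$ vanishes on $\Lambda_j$, and let $u_0$ be the lowest vertex with $\lambda_{u_0}\ne0$. Some face $G$ of codimension exactly $j$ has $u_0$ as its highest vertex, and so contains no other vertex $u$ with $\lambda_u\neq0$. Taking the limit above gives $\lambda_{u_0}\Theta(G,u_0)=0$, a contradiction. So the $\Omega_u$ with $u\in U$ are linearly independent on $\Lambda_j$.
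\end{proof}

\begin{theorem}\label{hvector}
Let $P$ be a $d$-polytope with $v$ vertices. Then $(h_0,\ldots,h_d)$ is an $M$-sequence with sum $v$, and its partial sums $w_j$ have the following properties.

(i) For $1\le m\le d-1$, we have $f_m(P)\ge\sum_{j=0}^{d-1}\binom{d-1-j}{m-1}w_j$.

(ii) For $0\le j\le d-1$, we have $w_j+w_{d-1-j}\ge v$.

(iii) If $P$ is not simple and $1\le j\le d-2$, then $w_j+w_{d-1-j}\ge v+1$.

(iv) If $P$ is simple, then $(h_0,\ldots,h_d)$ is its usual $h$-vector, and equality holds in (i) and (ii).
\end{theorem}

\begin{proof}
Lemma~\ref{triangular} with $j=d$ gives $w_d=v$, so the first assertion follows from Lemma~\ref{macaulay}. Part (i) is Lemma~\ref{count} after summation by parts.

Apply Lemma~\ref{triangular} to a height function and to its negative. Then $w_j+w_{d-1-j}$ is at least the number of vertices with $d^-(u)\ge d-j$ plus the number with $d^+(u)\ge j+1$. By Lemma~\ref{updown}, every vertex is counted at least once, which gives (ii). With the height function of Lemma~\ref{nonsimple}, some vertex is counted twice, which gives (iii).

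If $P$ is simple, the $j$th entry of its usual $h$-vector counts the vertices with $d^-(u)=d-j$. It is well known that the partial sums $w'_j$ of this vector give equality in (i) and (ii). Lemma~\ref{triangular} gives $w_j\ge w'_j$, while (i) with $m=1$ gives $\sum_{j<d}w_j\le f_1(P)=\sum_{j<d}w'_j$. Hence $w_j=w_j'$ for all $j$.
\end{proof}

Gr\"unbaum's inequality, first proved in full in \cite{X1}, now follows quickly.

\begin{corollary}
If $P$ is a $d$-polytope with $v\le2d$ vertices, then $f_m(P)\ge\phi_m(v,d)$ for $1\le m\le d-1$.
\end{corollary}

\begin{proof}
In an $M$-sequence, once an entry $h_i$ with $i\ge1$ is at most $1$, so are all later entries. Hence $w_j\ge\min\{2j+1,\,v-(d-j)\}$. These minima are the partial sums of $(1,2,\ldots,2,1,\ldots,1)$, in which $2$ occurs $v-d-1$ times. So
$$f_m(P)\ge\sum_{j=0}^d\binom{d-j}m+\sum_{j=1}^{v-d-1}\binom{d-j}m=\phi_m(v,d).\qedhere$$
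\end{proof}

\section{Polytopes with any number of vertices}

We begin with the minimisers. Let $g_i$ be the number of members of $\cO_N$ of degree $i$. Divisors of a monomial precede it, so $(g_0,\ldots,g_\delta)$ is an $M$-sequence. By the theorem of Billera and Lee \cite{BL}, there is then a simple $d$-polytope $S_N$ whose $h$-vector has $g_0+\cdots+g_j$ in positions $j$ and $d-j$, for $0\le j\le\delta$. Its face numbers are
$$f_m(S_N)=\sum_{i=0}^\delta g_i\sum_{j=i}^{d-i}\binom{d-j}m=\Phi_m(N).$$
In particular, $S_N$ has $v_N$ vertices. Denote the partial sums of its $h$-vector by $x_0,\ldots,x_d$, so that $x_j+x_{d-1-j}=v_N$.

\begin{lemma}\label{shadow}
Let $(w_0,\ldots,w_d)$ be an $M$-sequence. If $w_j\ge x_j$ for some $j\le\delta$, then $w_i\ge x_i$ for all $i\le j$.
\end{lemma}

\begin{proof}
Introduce two variables $s,t$ ahead of $z_1,z_2,\ldots$, and order monomials by the same rule as before. For $j\le\delta$, let $X_j$ be the set of monomials of degree $j$ of the form $s^at^b\nu$ with $\nu\in\cO_N$. Then
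$$|X_j|=\sum_{i\le j}g_i(j-i+1)=x_j.$$
Moreover, $X_j$ consists of the first $x_j$ monomials of degree $j$, and its divisors of degree $j-1$ are exactly the members of $X_{j-1}$.

Macaulay's theorem \cite[\S8.5]{Z} says that, among all sets of a given number of monomials of degree $j$, the initial segment in this order has the fewest divisors of degree $j-1$. So $w_j\ge x_j$ implies $w_{j-1}\ge x_{j-1}$.
\end{proof}

Here is the main result. The term $\binom1m$ in part (ii) vanishes unless $m=1$.

\begin{theorem}\label{main}
Let $P$ be a $d$-polytope with $v$ vertices, where $d\ge3$. Let $N\ge1$ and $1\le m\le d-1$.

(i) If $v\ge v_N$, then $f_m(P)\ge\Phi_m(N)+\rho_m(v-v_N)$.

(ii) If $P$ is not simple and $v\ge v_N-1$, then $f_m(P)\ge\Phi_m(N)+\rho_m(v+1-v_N)-\binom1m$.

(iii) If $v\ge v_N$ and $f_m(P)=\Phi_m(N)$ for some $m$ with $2\le m\le\lceil d/2\rceil$, then $P$ is simple and has the same face numbers as $S_N$.
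\end{theorem}

\begin{proof}
Take the numbers $w_j$ of Theorem~\ref{hvector}, and put
$$\epsilon_j=w_j-x_j,\qquad \beta_j=\binom{d-1-j}{m-1},\qquad \gamma_j=\tfrac12\min\{\beta_j,\beta_{d-1-j}\}.$$
The $\beta_j$ are nonincreasing in $j$. Also $\sum_{j=0}^{d-1}\gamma_j=\rho_m$ and $\gamma_0+\gamma_{d-1}=\binom1m$. Let $e=d-1-\delta$, which equals $\delta$ or $\delta-1$. Applying Theorem~\ref{hvector} to both $P$ and $S_N$, we obtain
\begin{equation}\label{split}
f_m(P)-\Phi_m(N)\ge\sum_{j=0}^{d-1}\beta_j\epsilon_j
=\sum_{j=0}^{e}(\beta_j-\beta_{d-1-j})\epsilon_j+\sum_{j=0}^{d-1}\gamma_j(\epsilon_j+\epsilon_{d-1-j}).
\end{equation}

Note that $1\le e\le d-2$. So under the hypotheses of either (i) or (ii), Theorem~\ref{hvector} gives $w_e+w_\delta\ge v_N=x_e+x_\delta$. Thus $w_e\ge x_e$ or $w_\delta\ge x_\delta$. The $w_j$ form an $M$-sequence, so in both cases Lemma~\ref{shadow} gives $\epsilon_j\ge0$ for all $j\le e$. Hence every term of the first sum on the right of \eqref{split} is nonnegative.

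(i) By Theorem~\ref{hvector}(ii), we have $\epsilon_j+\epsilon_{d-1-j}\ge v-v_N$ for every $j$. So the second sum is at least $\rho_m(v-v_N)$.

(ii) By Theorem~\ref{hvector}(iii), we now have $\epsilon_j+\epsilon_{d-1-j}\ge v+1-v_N$, except that for $j=0$ and $j=d-1$ the bound is smaller by one. So the second sum is at least $\rho_m(v+1-v_N)-\binom1m$.

(iii) Here $\rho_m>0$ and $\binom1m=0$, so (i) and (ii) show that $v=v_N$ and that $P$ is simple. By Theorem~\ref{hvector}(iv), $\epsilon_j+\epsilon_{d-1-j}=0$ for all $j$. If $j<d-1-j$, then $d-1-j\ge\lceil d/2\rceil\ge m\ge2$, so $\beta_j>\beta_{d-1-j}$, and \eqref{split} forces $\epsilon_j=0$. Hence every $\epsilon_j$ is zero, and $P$ has the same $h$-vector as $S_N$.
\end{proof}

Part (i) with $N=1$ contains Hinman's inequality. Part (ii) with $m=1$ says that a nonsimple polytope has $2f_1-df_0\ge d-2$, a theorem of \cite{PUY2}. For $1\le r\le\delta$ we have $v_{r+1}=(r+1)(d-r+1)$. So the product of an $r$-simplex and a $(d-r)$-simplex minimises every face number among the $d$-polytopes with at least as many vertices.

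Another choice of $N$ settles Kalai's conjecture, and also the case of equality.

\begin{theorem}\label{gubc}
Let $n>d\ge3$, and let $Q$ be any $d$-polytope with $f_{d-1}(Q)\ge f_{d-1}(C(n,d))$. Then $f_k(Q)\ge f_k(C(n,d))$ for $0\le k\le d-1$. If equality holds for some $k\le d-3$, then $Q$ is a simplicial neighbourly polytope with $n$ vertices.
\end{theorem}

\begin{proof}
Choose $N$ so that $\cO_N$ consists of all monomials of degree at most $\delta$ in $z_1,\ldots,z_{n-d-1}$. Then $g_i=\binom{n-d-2+i}i$ for $1\le i\le\delta$, which is the $g$-vector of $C(n,d)$. So we may take $S_N$ to be the dual of $C(n,d)$, and $x_j=\binom{n-d+j}j$ for $j\le\delta$. The inequalities follow by applying Theorem~\ref{main}(i) to the dual $P$ of $Q$, with $m=d-1-k$.

Suppose that equality holds, with $m\ge2$. If $d=3$, use Theorem~\ref{main}(iii). If $d\ge4$, then $\beta_1>\beta_{d-2}$. All terms on the right of \eqref{split} are nonnegative, so $\epsilon_1=0$, that is, $w_1=n-d+1$. As the $w_j$ form an $M$-sequence, $w_j\le\binom{n-d+j}j=x_j$ for $j\le\delta$. Hence $w_e+w_\delta\le v_N\le f_0(P)$.

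Theorem~\ref{hvector} now shows that $P$ is simple and that $w_\delta=x_\delta$. By Lemma~\ref{shadow}, $w_j=x_j$ for all $j\le\delta$. So $Q$ is simplicial with the $h$-vector of $C(n,d)$, and is therefore neighbourly with $n$ vertices.
\end{proof}

\section{Exact minima}

Theorem~\ref{main} determines $\min F_m(v_N,d)$. Between consecutive numbers $v_N$, it loses at most the faces of one simplex facet.

\begin{proposition}\label{near}
If $v_N\le v<v_{N+1}$ and $1\le m\le d-1$, then
$$\Phi_m(N)\le\min F_m(v,d)\le\Phi_m(N)+\binom d{m+1}.$$
\end{proposition}

\begin{proof}
Only the upper bound for $v=v_N+s$, with $1\le s\le d-2$, needs proof. Take a vertex $u$ of $S_N$. Cut it off by the hyperplane through $d-1-s$ of its neighbours and through the midpoints of the other $s+1$ edges at $u$. Since $u$ is simple, the part removed is a simplex with apex $u$, and the new facet is a $(d-1)$-simplex. We lose one vertex and gain $s+1$. The $m$-faces outside the new facet come from distinct $m$-faces of $S_N$.
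\end{proof}

When $d$ is odd, every $v_N$ is even, and no simple $d$-polytope has an odd number of vertices. For odd $v$ we therefore need polytopes which give equality in Theorem~\ref{main}(ii). We obtain them from the construction of Billera and Lee \cite{BL}, in dual form, by letting the cutting hyperplane pass through a vertex.

\begin{proposition}\label{odd}
Let $d\ge5$ be odd and $N\ge2$. Suppose that the last monomial of $\cO_N$ is not divisible by the square of its last variable. Then some $d$-polytope has exactly $\Phi_m(N)-\binom1m$ faces of dimension $m$, for $0\le m\le d-1$.
\end{proposition}

\begin{proof}
Let $z_r$ be that last variable. Call a nonempty set of monomials of degree at most $\delta$ in $z_1,\ldots,z_r$ \emph{admissible} if it contains, along with each member, all its divisors and all preceding monomials of the same degree. The sets $\cO_1,\ldots,\cO_N$ are admissible. Let $\mu$ be the first quadratic monomial outside $\cO_N$. By hypothesis $z_1,\ldots,z_r\in\cO_N$ and $z_r^2\notin\cO_N$, so $\cO_N\cup\{\mu\}$ is admissible too.

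Put $n=d+r+2$ and $t_i=T^{(d+2)^i}$ for $1\le i\le n$, where $T$ is large. The real polynomials $p$ of degree at most $d+1$ with all $p(t_i)\ge0$ and $\sum_ip(t_i)=1$ form a simple $(d+1)$-polytope $\Delta$, dual to $C(n,d+1)$. Write $p_\tau(t)=\prod_{i\in\tau}(t-t_i)$. By Gale's evenness condition, the vertices of $\Delta$ are, up to positive factors,
\begin{itemize}
\item the $p_\tau$ for which $\tau\subseteq\{1,\ldots,n\}$ is a union of $\delta+1$ disjoint pairs $\{i,i+1\}$, and
\item the $-p_\tau$ for which $\tau$ is the disjoint union of $\{1,n\}$ and $\delta$ such pairs.
\end{itemize}
Two vertices are adjacent when their sets $\tau$ share $d$ elements.

Setting $z_0=1$, write each monomial of degree at most $\delta$ in $z_1,\ldots,z_{r+1}$ as $\nu=z_{a_1}\cdots z_{a_\delta}$, with $0\le a_1\le\cdots\le a_\delta$. Put
$$\tau(\nu)=\{1,2\}\cup\bigcup_{s=1}^\delta\{2s+1+a_s,\ 2s+2+a_s\},\qquad p_\nu=p_{\tau(\nu)}.$$
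The $p_\nu$ are exactly the vertices of the first kind which vanish at $t_1$.

We first show that, for each admissible set $\cO$, there is a linear functional $L_\cO$ which is negative at the $p_\nu$ with $\nu\in\cO$ and positive at all other vertices. For $1\le j\le\delta$, let $\nu_j$ be the first monomial of degree $j$ outside $\cO$, and put $q_j=d+2-2j$. Then $q_j\in\tau(\nu)$ if $\deg\nu<j$, and $q_j\notin\tau(\nu)$ if $\deg\nu=j$. Define
$$L_\cO(p)=Kp(t_1)+2\sum_{j=1}^\delta\frac{p(t_{q_j})}{p_{\nu_j}(t_{q_j})}-(\text{the coefficient of $t^{d+1}$ in $p$}),$$
where $K>0$ is chosen after $T$. This is positive at the vertices of the second kind. For large $K$, it is also positive at the vertices which do not vanish at $t_1$.

It remains to consider the $p_\nu$. If $q\notin\tau(\nu)$, then $p_\nu(t_q)\sim\prod_{i\in\tau(\nu)}t_{\max\{i,q\}}$ as $T\to\infty$. Suppose that $q_j\notin\tau(\nu)\cup\tau(\nu')$, and that the sequences $(a_s)$ and $(a_s')$ of $\nu$ and $\nu'$ last differ at an index $s>\delta-j$, with $a_s<a_s'$. Then
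\begin{equation}\label{ratio}
p_\nu(t_{q_j})/p_{\nu'}(t_{q_j})\to0 .
\end{equation}
Indeed, cancel the pairs beyond the $s$th, and put $i=2s+2+a_s'>q_j$. The denominator retains the factor $t_i=t_{i-1}^{d+2}$, while the numerator has at most $d+1$ factors, none larger than $t_{i-1}$.

If $\nu\notin\cO$ has degree $j$, then $\nu$ equals or follows $\nu_j$. By \eqref{ratio}, the $j$th quotient in $L_\cO(p_\nu)$ is at least $1$ for large $T$, so $L_\cO(p_\nu)>0$. Now let $\nu\in\cO$. For each $j$, either $p_\nu(t_{q_j})=0$, or the product of the last $j$ factors $z_{a_s}$ of $\nu$ is a member of $\cO$ of degree $j$, and so precedes $\nu_j$. By \eqref{ratio}, $L_\cO(p_\nu)\to-1$. There are finitely many admissible sets, so one $T$ works for all of them. Let $Q_\cO$ be the section of $\Delta$ by the hyperplane $L_\cO=0$.

Next suppose that $\cO$ and $\cO'=\cO\cup\{\nu\}$ are admissible, with $\nu\notin\cO$ and $\deg\nu=i$. We claim that exactly $i$ neighbours of $p_\nu$ belong to $\{p_{\nu'}:\nu'\in\cO\}$. Each neighbour arises by exchanging one element of $\tau(\nu)$ for another.
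\begin{itemize}
\item Removing the right element of one of the last $i$ pairs lowers some of the $a_s$. This gives a member of $\cO$, since admissible sets are closed under such lowering.
\item Removing the right element of any other pair gives a vertex of the second kind.
\item Removing the element $1$ gives a vertex which does not vanish at $t_1$.
\item Removing the left element of any other pair raises some of the $a_s$. The result is not in $\cO$, since $\nu$ is not.
\end{itemize}
This proves the claim.

Some positive combination $L$ of $L_\cO$ and $L_{\cO'}$ vanishes at $p_\nu$. At every other vertex it has their common sign. As $\Delta$ is simple, $\binom i{m+1}$ of the $(m+1)$-faces through $p_\nu$ have $L<0$ at all their other vertices, and $\binom{d+1-i}{m+1}$ have $L>0$ at all their other vertices. The $m$-faces of a hyperplane section correspond to the $(m+1)$-faces with vertices strictly on both sides, together with the $m$-faces lying in the hyperplane. Hence
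$$f_m(Q_{\cO'})=f_m(Q_\cO)+\binom{d+1-i}{m+1}-\binom i{m+1}.$$
The section by $L=0$ has $f_m(Q_\cO)-\binom i{m+1}$ faces of dimension $m$, with one more when $m=0$.

Now $Q_{\cO_1}$ is a simplex, so $f_m(Q_{\cO_N})=\Phi_m(N)$ by induction. The section by $L=0$ for $\cO=\cO_N$ and $\nu=\mu$, where $i=2$, is the required polytope.
\end{proof}

\begin{theorem}\label{exact}
Fix $d\ge4$, and let $1\le m\le d-1$.

(i) For every $N$, we have $\min F_m(v_N,d)=\Phi_m(N)$.

(ii) If $d$ is odd and $N$ is as in Proposition~\ref{odd}, then $\min F_m(v_N-1,d)=\Phi_m(N)-\binom1m$.

(iii) In each of these cases, one polytope attains the minimum for all $m$. The number of integers $v\le x$ covered by neither case is $O(x^{1-1/\delta})$, with a constant depending only on $d$.
\end{theorem}

\begin{proof}
Part (i) follows from Theorem~\ref{main}(i) and the polytope $S_N$. In (ii) the number $v_N-1$ is odd, so the polytopes concerned are not simple. Theorem~\ref{main}(ii) and Proposition~\ref{odd} then give the result.

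For (iii), call a monomial \emph{bad} if its degree is less than $\delta$, or if it is divisible by the square of its last variable. If the $N$th monomial is not bad, then $v_N-v_{N-1}$ is $1$ for even $d$ and $2$ for odd $d$, and every integer in $(v_{N-1},v_N]$ is covered. If it is bad, at most $d-2$ integers in this interval are not covered.

Choose $r=O(x^{1/\delta})$ with $\binom{r+\delta}\delta\ge x$. Since $v_N\ge N$, only monomials in $z_1,\ldots,z_r$ are relevant to integers $v\le x$, and $O(r^{\delta-1})$ of these are bad.
\end{proof}

For the values of $v$ not covered by Theorem~\ref{exact}, we have in general only the bounds of Theorem~\ref{main} and Proposition~\ref{near}. For $v\le3d-1$ the results of \cite{PW,PY,X1,X2} are often sharper than these. A complete formula would have to involve arithmetic: McMullen \cite{M2} showed that $\min F_{d-1}(2d+1,d)$ is $d+3$ or $d+2$ according as $d$ is prime or composite.

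Bj\"orner \cite{Bj} extended Theorem~\ref{kalai}, for simplicial polytopes, to any two face numbers. Theorem~\ref{gubc} extends to general polytopes only the case in which one of them is the number of facets.

\begin{question}
Let $Q$ be any $d$-polytope with $f_s(Q)\ge f_s(C(n,d))$ for some $s<d-1$. Must $f_r(Q)\ge f_r(C(n,d))$ for all $r<s$?
\end{question}

\end{document}
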